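\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\RE}{Re}
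\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Simple central zeros in corank at most two]
{Simple central zeros of conjugate self-dual Rankin--Selberg $L$-functions in corank at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n$ over a quadratic extension of number fields, with $n\geq3$. We show that $L(s,\Pi\times\sigma)$ has a simple zero at the center for infinitely many conjugate self-dual cuspidal representations $\sigma$ of $\GL_m$, where $m=n$, $m=n-1$, or, for even $n$, $m=n-2$. The only hypothesis is a root number condition, which is empty for odd $n$ and automatic for regular algebraic $\Pi$ over a CM field. The proof rests on an asymptotic formula for a first moment, whose main term is an Asai $L$-value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

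\subsection{Central derivatives and the arithmetic Gan--Gross--Prasad conjecture}

Let $E/F$ be a quadratic extension of number fields, with Galois involution $\tc$ and quadratic character $\eta$. A unitary cuspidal representation $\Pi$ of $\GL_n(\bA_E)$ is \emph{conjugate self-dual} if $\Pi\circ\tc\simeq\Pi^\vee$. Exactly one of its two Asai $L$-functions $L(s,\Pi,\As^\pm)$ then has a pole at $s=1$. One calls $\Pi$ \emph{conjugate orthogonal} if the sign is $+$, and \emph{conjugate symplectic} otherwise.

Consider two such representations $\Pi$ and $\sigma$ of opposite signs, of ranks $n\geq m$. We call $n-m$ the \emph{corank}. According to \cite{GGP}, the central value of the complete $L$-function $L(s,\Pi\times\sigma)$ governs Fourier--Jacobi periods on unitary groups when the corank is even, and Bessel periods when it is odd. When the root number is $-1$, the central derivative is expected to govern algebraic cycles. In corank zero, this is Liu's conjecture on Fourier--Jacobi cycles \cite[Conjectures~1.4 and~1.5]{Liu21}. Such a conjecture predicts a nonzero cycle only if the zero is simple. Thus one wants to know whether a \emph{given} $\Pi$ has any twist with a simple central zero. The smaller the rank of the twist, the harder the question.

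Fix a nontrivial character $\psi$ of $(E+\bA_F)\backslash\bA_E$. Twisting by a conjugate symplectic character exchanges the two signs, so there is no loss in taking $\Pi$ conjugate symplectic.

\begin{theorem}[Subsection~\ref{ss:end}]\label{th:main}
Let $\Pi$ be a conjugate symplectic cuspidal representation of $\GL_n(\bA_E)$ with $n\geq3$. Suppose that we are in one of the following two cases.
\begin{enumerate}
\item The rank $n$ is even, $m\in\{n-2,n-1,n\}$, and
\begin{equation}\label{eq:hyp}
\epsilon(\tfrac12,\Pi_v\otimes\chi,\psi_v)=-1
\end{equation}
for some place $v$ of $F$ nonsplit in $E$ and some character $\chi$ of $E_v^\times/F_v^\times$.
\item The rank $n$ is odd and $m\in\{n-1,n\}$.
\end{enumerate}
Then there are infinitely many conjugate orthogonal cuspidal representations $\sigma$ of $\GL_m(\bA_E)$ such that
\[
L(\tfrac12,\Pi\times\sigma)=0,\qquad L'(\tfrac12,\Pi\times\sigma)\neq0.
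\]
We may require that at every nonsplit archimedean place, $\sigma$ is induced from characters $\arg^{2k_1},\dots,\arg^{2k_m}$ with distinct integers $k_i$, where $\arg(z)=z/\sqrt{z\bar z}$.
\end{theorem}

There is no assumption on the signature of $E/F$, or on the ramification, temperedness or algebraicity of $\Pi$. Condition \eqref{eq:hyp} holds whenever one twist of $\Pi$ by a conjugate orthogonal automorphic character has root number $-1$. Some condition is necessary for even $n$: if the parameter of $\Pi_v$ has the form $M\oplus M^{\tc\vee}$ at every nonsplit place, then all the root numbers in question are $+1$.

\begin{corollary}\label{co:cm}
Let $E/F$ be a CM extension and $\Pi_1$ a regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\bA_E)$ with $n\geq3$. Let $\mu$ be a conjugate symplectic automorphic character. Let $m=n$, or let $n$ be even and $m=n-2$. Then $L(s,\Pi_1\times\Pi_2\otimes\mu)$ has a simple zero at $s=\frac12$ for infinitely many regular algebraic conjugate self-dual cuspidal representations $\Pi_2$ of $\GL_m(\bA_E)$.
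\end{corollary}

\begin{remark}
We do not prove any case of the height formula conjectured in \cite{Liu21}. Moreover, the representations $\Pi_2$ that we obtain have very regular weights, whereas \cite{Liu21} works with the minimal weight. The case where $n$ is odd and $m=n-2$ also escapes our argument; see Remark~\ref{re:odd}.
\end{remark}

\subsection{A first moment approach}

The period of a function on $\GL_m(E)\backslash\GL_m(\bA_E)$ over $\GL_m(\bA_F)$ detects only the conjugate orthogonal part of its cuspidal spectrum. Applied to the kernel of a Rankin--Selberg integral, it therefore gives a first moment of $L(\frac{1+s}{2},\Pi\times\sigma)$ over conjugate orthogonal $\sigma$. In coranks one and zero, these are the periods on the general linear side of the relative trace formulae of Jacquet--Rallis \cite{JR} and Liu \cite{Liu14}. We estimate them rather than compare them with unitary groups.

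The main observation is that, in coranks one and two, an average of these moments is the integral of a cusp form in $\Pi$, over $\GL_n(F)\backslash\GL_n(\bA_F)$, against a sum over the rational points of the quadric
\[
x_1y_1+\dots+x_ny_n=d.
\]
Here $d=1$ in corank one and $d=0$ in corank two. We let the denominators of $x$ and $y$ grow to size $T$ at one split place. Dirichlet's hyperbola method then gives the following formula.

\begin{theorem}[Proposition~\ref{pr:asymptotic}]
For $n\geq3$ and $n-2\leq m\leq n$, the normalized moment equals
\[
T^{ns}A^+(s)+T^{-ns}A^-(s)+O(T^{-3/4})\qquad(|s|\leq\tfrac18).
\]
The functions $A^\pm$ are holomorphic, and $A^+(0)$ is a nonzero multiple of the product of $L^S(1,\Pi,\As^+)$ and an explicit local integral.
\end{theorem}

We choose local test functions so that only cuspidal $\sigma$ with root number $-1$ contribute, \emph{for every} $s$, and so that $A^+(0)\neq0$. The derivative of the moment at $s=0$ then has size $\log T$, which forces a simple zero.

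\subsection{Relation with earlier work}

For $\GL_2$, twists with a simple central zero were found by Bump--Friedberg--Hoffstein \cite{BFH} and Murty--Murty \cite{MM} among quadratic characters. For anticyclotomic characters, which is our setting with $m=1$ and $n\leq2$, see Rohrlich \cite{Roh}, Cornut--Vatsal \cite{CV}, Templier \cite{Tem}, and recently Yang \cite{Yan}.

In higher rank, the published results known to us for a fixed $\Pi$ concern central \emph{values}. In corank one they come from the relation with unitary periods; see \cite{GJR,Zha}. For twists by characters, see \cite{JZ} and \cite[Conjecture~1.15]{Liu21}. These arguments start from a nonzero period, so they say nothing when the root number is $-1$.

Several ingredients are borrowed. Period integrals were used to evaluate higher rank Rankin--Selberg moments by Blomer \cite{Blo} and Jana \cite{Jan}. The main term comes from Flicker's integral \cite{Fli}. The $\SL_2$ symmetry that bounds our error term is that of the Weil representation of a split quadratic space. Lemma~\ref{le:injective} is a qualitative form of the local unfolding of Beuzart-Plessis \cite{BP}.

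\subsection{Structure of the article}

In Section~\ref{s:prelim}, we collect the standard results that we use. In Section~\ref{s:periods}, we prove the asymptotic formula. In Section~\ref{s:test}, we construct test functions on $\GL_m(F)\backslash\GL_m(E)$. In Section~\ref{s:proof}, we relate the periods to $L$-functions and prove Theorem~\ref{th:main}.

\subsection{Notation and conventions}

\begin{itemize}
\item Put $\bA=\bA_F$. Fix $\delta\in E^\times$ with $\delta^\tc=-\delta$, and put $\psi_F(x)=\psi(\delta x)$ for $x\in\bA$. The absolute value $|\;|$ of $\bA^\times$ is extended to $\bA_E^\times$ by $|x|=|xx^\tc|^{1/2}$, and likewise locally. Thus the modulus of $E$ is $|\;|^2$.
\item Put $H_r=\GL_{r,F}$ and $G_r=\operatorname{Res}_{E/F}\GL_r$. For $r<n$, we embed $G_r$ in $G_n$ as the upper left block. Let $N_r\subseteq G_r$ be the upper unipotent subgroup, with the generic character defined by $\psi$, and put $N_r^H=N_r\cap H_r$. Let $e_1,\dots,e_n$ be the standard row vectors.
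\item For an $F$-group $J$, put $[J]=J(F)\backslash J(\bA)$. We write $\|g\|$ for the usual height of an invertible matrix, local or ad\`elic. We decompose $g\in H_n(\bA)$ as $zg_0$, with $|\det g_0|=1$ and $z$ a positive real scalar, so that $|z|^n=|\det g|$.
\item Measures on vector spaces are self-dual. The other Haar measures affect our formulae only by positive constants, which we omit.
\item Throughout, $\Pi$ is conjugate symplectic of rank $n\geq3$, realized on its smooth vectors, and $n-2\leq m\leq n$.
\item The letter $S$ denotes a finite set of places of $F$ containing the archimedean and dyadic ones, outside which $E/F$, $\Pi$, $\psi$, $\psi_F$ are unramified and $\delta$ is a unit. We fix a split place $v_0\notin S$, with uniformizer $\varpi$ and residue cardinality $q$. For $k\geq1$, put $a=\varpi^k\in\bA^\times$ and $T=q^k=|a|^{-1}$.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

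In this section, we recall some facts on zeta integrals (Subsection~\ref{ss:zeta}), compute root numbers (Subsection~\ref{ss:root}), and bound some sums over rational points (Subsection~\ref{ss:lattice}).

\subsection{Zeta integrals}\label{ss:zeta}

If $\varphi\in\Pi$ is spherical outside $S$, we write its Whittaker function as $W\otimes W^S$, with $W^S$ the normalized spherical one. We use the following known results.

\smallskip
\noindent\textbf{(A)} \emph{Asai integrals} (\cite{Fli,FZ}; see \cite{BP} for the local convergence). A cuspidal representation is conjugate orthogonal if and only if it is trivial on $\bA^\times$ and has a nonzero period over $\bA^\times\backslash[H_r]$. Consequently, the central character $\omega_\Pi$ restricts to $\eta^n$ on $\bA^\times$, and every $\varphi\in\Pi$ has integral zero over the part $|\det|=1$ of $[H_n]$. The function $L^S(u,\Pi,\As^+)$ is holomorphic and nonzero at $u=1$. For $\RE u$ large, put
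\[
Z(u,\varphi,\Psi)=\int_{[H_n]}\varphi(g)|\det g|^u\sum_{x\in F^n\setminus0}\Psi(xg)\rd g.
\]
If $\varphi$ is spherical outside $S$ and $\Psi=\Psi_S\otimes\bigotimes_{v\notin S}\one_{O_{F_v}^n}$ is Schwartz, then
\begin{gather*}
Z(u,\varphi,\Psi)=L^S(u,\Pi,\As^+)Z_S(u,W,\Psi_S),\\
Z_S(u,W,\Psi_S)=\int_{(N_n^H\backslash H_n)(F_S)}W(g)\Psi_S(e_ng)|\det g|^u\rd g.
\end{gather*}
The last integral converges absolutely for $\RE u\geq1$. So does
\[
\beta(W)=\int_{(N_{n-1}^H\backslash H_{n-1})(F_S)}W(h)\rd h,
\]
which is a continuous functional, invariant under the stabilizer of $e_n$ in $H_n(F_S)$.

For Schwartz $\Psi$, the function $Z(u,\varphi,\Psi)$ is entire and bounded in vertical strips. Indeed, in Tate's argument by Poisson summation, the polar terms are multiples of the vanishing integral above.

\smallskip
\noindent\textbf{(K)} \emph{Kirillov models} (\cite{GK,Jac10,Kem}). For every place $v$, every function in $C_c^\infty(N_{n-1}(F_v)\backslash G_{n-1}(F_v),\psi_v)$ is the restriction of a Whittaker function of $\Pi_v$.

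\smallskip
\noindent\textbf{(RS)} \emph{Rankin--Selberg integrals} (\cite{JPSS,Jac09,Cog}). For a column vector $y$ of length $n-1$, put $\mathrm{u}(y)=\left(\begin{smallmatrix}1_{n-1}&y\\&1\end{smallmatrix}\right)$. For $\xi\in E^{n-1}$, put
\[
\varphi_\xi(g)=\int_{E^{n-1}\backslash\bA_E^{n-1}}\varphi(\mathrm{u}(y)g)\psi(-\xi y)\rd y.
\]
Then $\varphi_\xi(g)$ is the sum of the values of the Whittaker function of $\varphi$ at $\gamma g$, over those $\gamma\in N_{n-1}(F)\backslash G_{n-1}(F)$ with last row $\xi$. For $g\in G_m(\bA)$, put
\[
\varphi^\flat(g)=\begin{cases}\varphi(g)&\text{if }m=n-1,\\ |\det g|^{-1}\varphi_{(0,\dots,0,1)}(g)&\text{if }m=n-2.\end{cases}
\]
This is a rapidly decreasing function on $[G_m]$. For $m=n$ and $\Phi\in\sS(\bA_E^n)$, put
\[
\mathscr{E}(g,\Phi,s)=|\det g|^{1+s}\int_{F^\times\backslash\bA^\times}\sum_{\xi\in E^n\setminus0}\Phi(z\xi g)\eta^n(z)|z|^{n(1+s)}\rd^\times z.
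\]
It converges for $\RE s>1$, and its continuation is holomorphic and of moderate growth for $|\RE s|<1$. Let $\varphi'$ belong to a cuspidal representation $\sigma$ of $G_m(\bA)$ trivial on $\bA^\times$. For factorizable data, the integral
\[
\int_{[G_m]}\varphi^\flat(g)\varphi'(g)|\det g|^s\rd g\quad(m<n),\qquad
\int_{\bA^\times\backslash[G_n]}\varphi(g)\varphi'(g)\mathscr{E}(g,\Phi,s)\rd g\quad(m=n)
\]
is the product of $L(\frac{1+s}2,\Pi\times\sigma)$ and an entire function.

\subsection{Root numbers}\label{ss:root}

Let $\sigma$ be conjugate self-dual and cuspidal. Then $L(s,\Pi^\vee\times\sigma^\vee)=L(s,\Pi\times\sigma)$. Hence the order of vanishing at $\frac12$ is odd if the product of the local factors $\epsilon_v(\sigma)=\epsilon(\frac12,\Pi_v\times\sigma_v,\psi_v)$ is $-1$. For a nonsplit place $v$ and a character $\chi$ of $E_v^\times/F_v^\times$, put $\epsilon_v(\chi)=\epsilon(\frac12,\Pi_v\otimes\chi,\psi_v)$.

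\begin{lemma}\label{le:root}
We have $\epsilon_v(\chi)\in\{\pm1\}$. Moreover:
\begin{enumerate}
\item If $v$ is split, then $\epsilon_v(\sigma)=1$.
\item If $v\notin S$ is inert, and either $n$ is even or $\sigma_v$ is unramified, then $\epsilon_v(\sigma)=1$.
\item If $n$ is even and $v$ is nonsplit, then $\epsilon_v(\chi)=1$ for all but finitely many $\chi$.
\item If $n$ is odd, $v$ is inert, and $\Pi_v,\psi_v$ are unramified, then $\epsilon_v(\chi)=(-1)^{c(\chi)}$, where $c(\chi)$ is the conductor exponent.
\item If $v$ is archimedean and nonsplit, then $\epsilon_v(\arg^{2k})$ is constant for large $k$. If $\Pi_v$ is induced from $\arg^{l_1},\dots,\arg^{l_n}$ with distinct odd $l_j$, then $\epsilon_v(\chi)$ takes both values.
\end{enumerate}
\end{lemma}

\begin{proof}
For a local parameter $M$, we have $\epsilon(\frac12,M,\psi_v)\epsilon(\frac12,M^\vee,\psi_v^{-1})=1$. Since $\psi\circ\tc=\psi^{-1}$, this gives
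\begin{equation}\label{eq:hyperbolic}
\epsilon(\tfrac12,M,\psi_v)\,\epsilon(\tfrac12,M^{\tc\vee},\psi_v)=1.
\end{equation}
The first assertion and (1) follow.

Part (2) is clear for unramified $\sigma_v$. If $n$ is even, the Satake parameters of $\Pi_v$ are stable under inversion and have product $1$, so both $-1$ and $1$ have even multiplicity. The parameter of $\Pi_v$ thus has the form $M\oplus M^{\tc\vee}$, and \eqref{eq:hyperbolic} applies.

By \cite{FQ}, we have $\epsilon(\frac12,\chi,\psi_v)=1$ for every $\chi$ trivial on $F_v^\times$. This gives (4), because $\omega_\Pi$ takes the value $-1$ at a uniformizer. For nonarchimedean $v$ and sufficiently ramified $\chi$, stability \cite{JS} gives
\[
\epsilon_v(\chi)=\epsilon(\tfrac12,\chi,\psi_v)^{n-1}\epsilon(\tfrac12,\omega_{\Pi,v}\chi,\psi_v),
\]
which is $1$ for even $n$.

Finally, let $v$ be archimedean, with $\Pi_v$ induced from the characters $\arg^{l_j}|\;|^{\nu_j}$. Then $\sum\nu_j=0$ and $\sum l_j\equiv n\bmod2$. By Tate's formula, $\epsilon_v(\arg^{2k})$ is the product of the $(-1)^{l_j}$ over those $j$ with $\pm(l_j+2k)<0$, the sign depending only on $\psi_v$. This proves (5) and the rest of (3).
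\end{proof}

\subsection{Sums over rational points}\label{ss:lattice}

We use two standard facts. Every bounded subset of $\sS(\bA^n\times\bA^n)$ is dominated by a single function $\Phi_1\otimes\Phi_1$ with $\Phi_1\in\sS(\bA^n)$. For every $N>n$, there exists $C$ such that
\begin{equation}\label{eq:lattice}
\sum_{x\in F^n\setminus0}|\Phi_1(txg_0)|\ll\|g_0\|^C|t|^{-N}\qquad(t\in\bA^\times,\ |\det g_0|=1).
\end{equation}
Powers of $\|g_0\|$ will always be absorbed by the rapid decay of $\varphi$ on a Siegel set.

\begin{lemma}\label{le:rank2}
Let $\Phi\in\sS(\operatorname{Mat}_{2,n}(\bA))$ and $N>n$. There exists $C$ such that
\[
\sum_{\substack{Y\in\operatorname{Mat}_{2,n}(F)\\ \operatorname{rank}Y=2}}|\Phi(hYzg_0)|\ll\|g_0\|^C|z|^{-2N},
\]
uniformly in $h\in\SL_2(\bA)$.
\end{lemma}

\begin{proof}
The sum depends only on the coset $h\SL_2(F)$. By reduction theory, we may assume $h=\omega\diag(t,t^{-1})$ with $\omega$ in a fixed compact set. The functions $\Phi(\omega\,\cdot)$ form a bounded set, and both rows of $Y$ are nonzero. By \eqref{eq:lattice}, the sum is $\ll\|g_0\|^C|tz|^{-N}|t^{-1}z|^{-N}$.
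\end{proof}

\section{Asymptotics of periods}\label{s:periods}

In this section, we define the periods and state their asymptotics (Subsection~\ref{ss:statement}). We treat coranks one and two in Subsection~\ref{ss:quadric}, and corank zero in Subsection~\ref{ss:equal}. In Subsection~\ref{ss:uniform}, we make the dependence on the data uniform.

\subsection{The periods}\label{ss:statement}

Suppose first that $m<n$. A \emph{datum} is a vector $D=\varphi\in\Pi$ that is spherical outside $S$. Put $g\cdot D=\Pi(g)\varphi$ for $g\in G_m(F_S)$, and put $\cB(D)=\beta(W)$.

Put $d=m-n+2\in\{0,1\}$. Let $\Omega$ be the variety of pairs $(x,y)$, consisting of a nonzero row and a nonzero column of length $n$, with $xy=d$. The group $H_n$ acts transitively on $\Omega$ by $(x,y)g=(xg,g^{-1}y)$. Let $J$ be the stabilizer of the point $o=(e_n,e_{m+1}^{\mathrm t})$. Explicitly,
\[
J=H_{n-1}\quad(d=1),\qquad
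J=\left\{\begin{pmatrix}h&0&*\\ *&1&*\\0&0&1\end{pmatrix}:h\in H_{n-2}\right\}\quad(d=0).
\]
Both groups are unimodular. Let $\Phi^S$ be the characteristic function of the integral pairs $(x,y)$ outside $S$, and put $\Phi_k^S(x,y)=\Phi^S(ax,ay)$. Define
\begin{align}
\cP(s,\varphi)&=\int_{[J]}\varphi(j)|\det j|^s\rd j,\notag\\
\cQ_k(s,D)&=\int_{J(\bA^S)\backslash H_n(\bA^S)}\Phi_k^S(og')|\det g'|^s\,\cP(s,\Pi(g')\varphi)\rd g'.\label{eq:Q}
\end{align}
We write $\cQ_k^{\mathrm{abs}}(s,D)$ for the same double integral with the integrand replaced by its absolute value.

Suppose now that $m=n$. A \emph{datum} is a pair $D=(\varphi,\Phi_S)$, with $\varphi$ as above and $\Phi_S\in\sS(E_S^n)$. Put
\[
g\cdot D=(\Pi(g)\varphi,\,|\det g|\Phi_S(\cdot\,g)),\qquad \cB(D)=Z_S(1,W,\Phi_S|_{F_S^n}).
\]
Let $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\one_{O_{E_v}^n}$, and put $\Phi_k(x+y\delta)=\Phi(ax+a^{-1}y\delta)$ for $x,y\in\bA^n$. Define
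\[
\cQ_k(s,D)=\int_{\bA^\times\backslash[H_n]}\varphi(h)\mathscr{E}(h,\Phi_k,s)\rd h,\qquad \cQ_k^{\mathrm{abs}}=|\cQ_k|.
\]

In all cases, $|\det g|^s\cQ_k(s,g\cdot D)$ and $\cB(g\cdot D)$ depend only on the coset $H_m(F_S)g$. Put $e=2n-2$ if $m<n$, and $e=n$ if $m=n$.

\begin{proposition}\label{pr:asymptotic}
Let $D$ be a datum. Uniformly for $k\geq1$ and $|s|\leq\frac18$, we have $\cQ_k^{\mathrm{abs}}(s,D)\ll_D T^{5n}$ and
\[
T^{-e}\cQ_k(s,D)=T^{ns}A^+(s,D)+T^{-ns}A^-(s,D)+O_D(T^{-3/4}),
\]
where $A^\pm(s,D)$ are holomorphic in $s$ and independent of $k$. Moreover,
\[
A^+(0,D)=c\cdot L^S(1,\Pi,\As^+)\cdot\cB(D)
\]
for a constant $c\neq0$ independent of $D$.
\end{proposition}

For the proof, fix a smooth function $\kappa$ on $\mathbb{R}_{>0}$ that vanishes on $(0,\frac12]$ and satisfies $\kappa(t)+\kappa(t^{-1})=1$. Then
\[
\kappa(t)=\frac1{2\pi i}\int_{\RE w=w_0}\widetilde\kappa(w)t^w\rd w\qquad(w_0>0).
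\]
Here $\widetilde\kappa$ decays rapidly in vertical strips, and its only pole is a simple one at $0$ with residue $1$.

\subsection{Coranks one and two}\label{ss:quadric}

We prove Proposition~\ref{pr:asymptotic} for $m<n$ in four steps.

\smallskip
\noindent\emph{Step 1: a sum over the quadric.} By \cite{DM}, $\varphi$ is a finite sum of vectors $\Pi(\rho)\varphi_1$, with $\rho\in C_c^\infty(H_n(F_S))$ and $\varphi_1$ a datum. It suffices to treat one of them. Put
\[
\Phi_S(og)=\int_{J(F_S)}\rho(jg)|\det jg|^{-s}\rd j.
\]
This is a holomorphic family in $C_c^\infty(\Omega(F_S))$ with support in a fixed compact set. As $\Omega(F_S)$ is a closed submanifold of $\prod_{v\in S}(F_v^n\setminus0)^2$, we may extend it to a holomorphic family of smooth functions on the latter space, again with support in a fixed compact set. We suppress $s$ from the notation; all the estimates below are uniform in it.

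Put $\Phi=\Phi_S\otimes\Phi^S$ and $\Phi_k(x,y)=\Phi(ax,ay)$. Since $\Omega(F)=J(F)\backslash H_n(F)$, unfolding gives
\begin{equation}\label{eq:theta}
\cQ_k(s,D)=\int_{[H_n]}\varphi_1(g)|\det g|^s\sum_{(x,y)\in\Omega(F)}\Phi_k(xg,g^{-1}y)\rd g.
\end{equation}
Apply \eqref{eq:lattice} to $x$ and $y$ with exponents $(3n,2n)$, and then with exponents $(2n,3n)$. The sum of the absolute values in \eqref{eq:theta} is
\[
\ll T^{5n}\|g_0\|^C\min(|\det g|,|\det g|^{-1}).
\]
The same holds with $|\rho|$ in place of $\rho$. This justifies the unfolding and proves the bound for $\cQ_k^{\mathrm{abs}}$.

Write \eqref{eq:theta} as $Q^++Q^-$ by inserting $\kappa(|\det g|)+\kappa(|\det g|^{-1})$. The substitution $g\mapsto(g^{\mathrm t})^{-1}$ turns $Q^-$ into an integral of the same shape as $Q^+$, with $\Pi^\vee$ and $-s$ in place of $\Pi$ and $s$, and with $x$ and $y$ exchanged. So it suffices to study $Q^+$.

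\smallskip
\noindent\emph{Step 2: Poisson summation in $y$.} Put $\widehat\Phi(x,\xi)=\int\Phi(x,y)\psi_F(\xi y)\rd y$, regarded as a function of the matrix with rows $x$ and $\xi$. Fix $x\in F^n\setminus0$. As $\Phi_S(\cdot,0)=0$, we may drop the condition $y\neq0$. Detecting the equation $xy=d$ by characters and applying Poisson summation, we get
\[
\sum_{y:\,xy=d}\Phi_k(xg,g^{-1}y)=T^n|\det g|\int_{F\backslash\bA}\sum_{\xi\in F^n}\widehat\Phi\bigl(axg,a^{-1}(\xi+bx)g\bigr)\psi_F(-bd)\rd b.
\]
The terms with $\xi\notin Fx$ are $\widehat\Phi(h_bYg)$, where
\[
Y=\begin{pmatrix}x\\ \xi\end{pmatrix}\text{ has rank two},\qquad h_b=\begin{pmatrix}a&0\\a^{-1}b&a^{-1}\end{pmatrix}\in\SL_2(\bA).
\]
In $Q^+$ we have $|\det g|\geq\frac12$. By Lemma~\ref{le:rank2}, these terms contribute $O(T^n)$, which is $O(T^{e-1})$ since $n\geq3$.

The terms with $\xi\in Fx$ add up to $|\det g|\Psi_k(xg)$, where
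\[
\Psi_k(x)=T^n\int_\bA\widehat\Phi(ax,a^{-1}bx)\psi_F(-bd)\rd b\qquad(x\in e_nH_n(\bA)).
\]
This function is a product. Its component at $S$ is
\[
\Psi_S(x)=\int_{xy=d}\Phi_S(x,y)\rd_xy,
\]
where $\mathrm{d}_xy$ is the quotient of $\mathrm{d}y$ by $\mathrm{d}(xy)$. It is smooth and compactly supported in $\prod_{v\in S}(F_v^n\setminus0)$. Writing $|x|$ for the sup norm, the component at $v_0$ is
\[
T^{n-1}|x|^{-1}\,\one\bigl(d\,T^{-1}\leq|x|\leq T\bigr).
\]
At the other places outside $S$, the same formula holds with $T=1$.

\smallskip
\noindent\emph{Step 3: the Asai integral.} By Mellin inversion, for large $w_0$ we have
\begin{equation}\label{eq:mellin}
Q^+=\frac1{2\pi i}\int_{\RE w=w_0}\widetilde\kappa(w)Z(1+s+w,\varphi_1,\Psi_k)\rd w+O(T^{e-1}).
\end{equation}
The integral $Z(u,\varphi_1,\Psi)$ depends on $\Psi$ only through the function
\[
x\longmapsto\int_{\bA^\times}\Psi(zx)\eta^n(z)|z|^{nu}\rd^\times z.
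\]
Let $\Psi^\circ=\Psi_S\otimes\bigotimes_{v\notin S}\one_{O_{F_v}^n}$, a Schwartz function. Outside $S$, both $\Psi_k$ and $\Psi^\circ$ are radial. Summing geometric series, we obtain
\[
Z(u,\varphi_1,\Psi_k)=T^{n-2+nu}\bigl(1-d\,(qT^2)^{1-nu}\bigr)\lambda_d(u)Z(u,\varphi_1,\Psi^\circ),
\]
where
\[
\lambda_1(u)=\frac{(1-q^{1-nu})^{-1}}{L^S(nu,\eta^n)},\qquad
\lambda_0(u)=\frac{L^S(nu-1,\eta^n)}{L^S(nu,\eta^n)}.
\]
The same computation with absolute values justifies \eqref{eq:mellin}. Since $n\geq3$, these Euler products converge absolutely for $\RE u\geq\frac34$. Thus $\lambda_d$ is holomorphic, bounded and nonzero there.

By (A), we may move the contour in \eqref{eq:mellin} to $\RE(1+s+w)=\frac34$, crossing only the pole at $w=0$. The new integral is $O(T^{e-n/4})$. The part of the residue involving $d\,(qT^2)^{1-nu}$ is $O(T^{n/8})$. Therefore
\[
Q^+=T^{e+ns}A^+(s,D)+O(T^{e-3/4}),\qquad A^+(s,D)=\lambda_d(1+s)Z(1+s,\varphi_1,\Psi^\circ).
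\]

\smallskip
\noindent\emph{Step 4: the value at $s=0$.} Let $W_1$ be the Whittaker function of $\varphi_1$ at $S$. For $x\in\prod_{v\in S}(F_v^n\setminus0)$, choose $g_x$ with $e_ng_x=x$. The measure $\mathrm{d}x\,\mathrm{d}_xy$ on $\Omega(F_S)$ is invariant under $H_n(F_S)$, and $\beta$ is invariant under the stabilizer of $e_n$. Hence, at $s=0$,
\begin{align*}
Z_S(1,W_1,\Psi_S)&=\int\Psi_S(x)\beta(\Pi(g_x)W_1)\rd x
=\int_{J(F_S)\backslash H_n(F_S)}\Phi_S(og)\beta(\Pi(g)W_1)\rd g\\
&=\int_{H_n(F_S)}\rho(g)\beta(\Pi(g)W_1)\rd g=\beta(W).
\end{align*}
Together with (A), this proves Proposition~\ref{pr:asymptotic} for $m<n$. \qed

\subsection{Corank zero}\label{ss:equal}

Let $m=n$, and put
\[
I(s,\varphi,\Phi)=\int_{[H_n]}\varphi(h)\kappa(|\det h|)|\det h|^{1+s}\sum_{\xi\in E^n\setminus0}\Phi(\xi h)\rd h.
\]
Let $\widehat\Phi$ now be the Fourier transform for the pairing $\psi(\xi\xi'^{\mathrm t})$. For $\xi=x+y\delta$ and $\xi'=x'+y'\delta$, this pairing is $\psi_F(xy'^{\mathrm t}+yx'^{\mathrm t})$. Thus the Fourier transform of $\Phi_k$ is $(\widehat\Phi)_k$. Put $\widetilde\varphi(g)=\varphi((g^{\mathrm t})^{-1})$. Poisson summation gives
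\[
\cQ_k(s,D)=I(s,\varphi,\Phi_k)+I(-s,\widetilde\varphi,(\widehat\Phi)_k),
\]
as the terms $\xi=0$ contribute nothing by (A).

In $I(s,\varphi,\Phi_k)$, write $h=zh_0$. By \eqref{eq:lattice}, the terms $\xi=x+y\delta$ with $y\neq0$ add up to
\[
O\bigl(\|h_0\|^C(1+T^{2n}|z|^{-2n})(T|z|)^{-2n}\bigr),
\]
so they contribute $O(1)$. Put $\Psi=\Phi|_{\bA^n}$. Since $\eta(a)=1$, the terms with $y=0$ contribute
\[
\frac1{2\pi i}\int_{\RE w=w_0}\widetilde\kappa(w)T^{n(1+s+w)}Z(1+s+w,\varphi,\Psi)\rd w=T^{n+ns}Z(1+s,\varphi,\Psi)+O(1),
\]
where we have moved the contour to $\RE(1+s+w)=0$. The second integral is treated in the same way. This proves Proposition~\ref{pr:asymptotic}, with $A^+(s,D)=Z(1+s,\varphi,\Psi)$. \qed

\subsection{Uniformity}\label{ss:uniform}

For a function $Q$ holomorphic near $0$, put
\[
\Delta_k(Q)=\frac{T^{-e}}2\left(Q(0)+\frac{Q'(0)}{n\log T}\right).
\]

\begin{corollary}\label{co:uniform}
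For $g\in G_m(F_S)$, put $Q_{k,g}(s)=|\det g|^s\cQ_k(s,g\cdot D)$.
\begin{enumerate}
\item We have $\lim_{k\to\infty}\Delta_k(Q_{k,g})=c\cdot L^S(1,\Pi,\As^+)\cB(g\cdot D)$.
\item Fix the nonarchimedean components of a factorizable datum, and restrict the nonarchimedean part of $g$ to a compact set. There exists $N_1$ such that, for every choice of the archimedean components of $D$,
\[
|\Delta_k(Q_{k,g})|+T^{-5n}|\det g|^{\RE s}\cQ_k^{\mathrm{abs}}(s,g\cdot D)\ll_D\|g_\infty\|^{N_1}
\]
uniformly in $k\geq1$ and $|s|\leq\frac18$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Proposition~\ref{pr:asymptotic} and Cauchy's estimate for the derivative of the error term.

For (2), the nonarchimedean part of $g\cdot D$ takes finitely many values. Fix one of them. The supremum over $k$ and $s$ of $T^{-5n}\cQ_k^{\mathrm{abs}}(s,\cdot)$ is a finite, lower semicontinuous seminorm on the Fr\'echet space $\Pi_\infty$, hence is continuous. In particular, the functionals $T^{-e}\cQ_k(0,\cdot)$ and $\Delta_k(\cQ_k)$ are continuous. They are pointwise bounded in $k$, hence equicontinuous by the Banach--Steinhaus theorem. For $m=n$, we use the version of that theorem for bilinear forms on $\Pi_\infty\times\sS(E_\infty^n)$. The representations on these spaces have moderate growth: for a continuous seminorm $\nu$, we have $\nu(g_\infty u)\ll_u\|g_\infty\|^N$ with $N$ depending only on $\nu$. Part (2) follows.
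\end{proof}

\section{Test functions on the symmetric space}\label{s:test}

In this section, we construct functions that select the local components of $\sigma$ (Subsection~\ref{ss:select}), and show that their Whittaker transforms are nonzero (Subsection~\ref{ss:whittaker}). We assume $m\geq2$.

Put $X_v=H_m(F_v)\backslash G_m(F_v)$. The map $g\mapsto(g^\tc)^{-1}g$ embeds $X_v$ in $G_m(F_v)$, and we let $\|x\|$ be the height of the image of $x$. For archimedean $v$, the polar decomposition shows that every $x\in X_v$ has a representative $g$ with $\|g\|\ll\|x\|$.

\begin{definition}
A smooth function $f_v$ on $X_v$ is an \emph{$N$-test function} if it is compactly supported, or if $v$ is archimedean and $f_v$ and all its right derivatives are $O(\|x\|^{-N})$.
\end{definition}

\subsection{Selecting local components}\label{ss:select}

Let $f=\bigotimes_vf_v$ be a product of $N$-test functions, with $f_v$ the characteristic function of $H_m(F_v)G_m(O_{F_v})$ for almost all $v$. If $N$ is large in terms of $m$ and $[F:\mathbb{Q}]$, the series
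\[
K_f(g)=\sum_{\gamma\in H_m(F)\backslash G_m(F)}f(\gamma g)
\]
converges absolutely, by comparison with a sum over a lattice of matrices. It is a function of uniform moderate growth on $\bA^\times\backslash[G_m]$.

Suppose that $S$ contains a nonarchimedean split place $v_1$. Fix a place $w_1$ of $E$ above it, and an inertial class $\mathfrak{s}$ of supercuspidal representations of $\GL_m(E_{w_1})$. For every nonsplit $v\in S$, choose distinct characters $\chi_{v,1},\dots,\chi_{v,m}$ of $E_v^\times/F_v^\times$. They are unitary, so the induced representation
\[
\sigma_v^\circ=\chi_{v,1}\times\dots\times\chi_{v,m}
\]
is irreducible. For archimedean $v$, write $\chi_{v,i}=\arg^{2k_{v,i}}$, and call $\min_{i\neq j}|k_{v,i}-k_{v,j}|$ the \emph{gap} at $v$.

\begin{proposition}\label{pr:test}
Let $N$ be large, and suppose that the gaps are sufficiently large in terms of $N$. There are nonzero $N$-test functions $f_v$ for $v\in S$ with the following property. For every choice of the $f_v$ outside $S$, the function $K_f$ is cuspidal and square-integrable, and every cuspidal representation $\sigma$ onto which it has nonzero projection satisfies:
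\begin{enumerate}
\item $\sigma$ is conjugate orthogonal;
\item $\sigma_{w_1}$ belongs to $\mathfrak{s}$;
\item $\sigma_v\simeq\sigma_v^\circ$ for every nonsplit $v\in S$.
\end{enumerate}
For nonarchimedean $v$, the function $f_v$ depends only on the choices made at $v$.
\end{proposition}

\begin{proof}
At $v_1$, we have $X_{v_1}\simeq\GL_m(E_{w_1})$. Take a nonzero $f_{v_1}$ in the Bernstein component $\mathfrak{s}$ of $C_c^\infty(X_{v_1})$. The representation that it generates has no proper Jacquet modules, so $K_f$ is cuspidal. Having uniform moderate growth, $K_f$ is rapidly decreasing modulo the center. Property (2) is clear. For a cusp form $\varphi'$ trivial on $\bA^\times$, we have
\[
\int_{\bA^\times\backslash[G_m]}K_f(g)\overline{\varphi'(g)}\rd g=\int_{H_m(\bA)\backslash G_m(\bA)}f(g)\int_{\bA^\times\backslash[H_m]}\overline{\varphi'(hg)}\rd h\rd g.
\]
By (A), this proves (1). At the other split places in $S$, take any nonzero $f_v\in C_c^\infty(X_v)$.

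Let $v$ be nonsplit and nonarchimedean. Conjugate duality is an algebraic involution of the Bernstein variety. Because the $\chi_{v,i}$ are distinct, the points near the cuspidal support of $\sigma_v^\circ$ are parametrized by the twists $\chi_{v,i}|\;|^{s_i}$ with $s_i$ small, and the involution acts by $s_i\mapsto-s_i$. So this cuspidal support is an isolated fixed point. Hence there is an element $\mathfrak{z}$ of the Bernstein center that equals $1$ at this point and vanishes at every other fixed point.

Integration over the flag variety of $H_m(F_v)$ is a nonzero $H_m(F_v)$-invariant functional on $(\sigma_v^\circ)^\vee$. Thus $\sigma_v^\circ$ is a quotient of $C_c^\infty(X_v)$, and we may choose a nonzero $f_v\in\mathfrak{z}\,C_c^\infty(X_v)$. If $\sigma$ occurs in $K_f$, then $\mathfrak{z}(\sigma_v)\neq0$. By (1), $\sigma_v$ has the same cuspidal support as $\sigma_v^\circ$, so the two are isomorphic.

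Let $v$ be nonsplit and archimedean. The space $X_v=\GL_m(\mathbb{R})\backslash\GL_m(\mathbb{C})$ has the same rank as $\mathrm{O}(m)\backslash\mathrm{U}(m)$, with the imaginary diagonal matrices as a Cartan subspace. For such a space, Flensted-Jensen \cite{Fle} constructs a nonzero, square-integrable, $\mathrm{U}(m)$-finite joint eigenfunction with parameter $\lambda$, whenever $\lambda$ is sufficiently regular and dominant and $\lambda+\rho-2\rho_c$ is the highest weight of an $\mathrm{O}(m)$-spherical representation. By \cite[Proposition~5.1]{KK}, this eigenfunction is $O(\|x\|^{-c_0d(\lambda)})$, where $c_0>0$ depends only on $m$ and $d(\lambda)$ is the distance from $\lambda$ to the walls.

In our case, the restricted roots have multiplicity two in $\mathfrak{gl}_m(\mathbb{C})$ and one in $\mathfrak{u}(m)$, so $\rho=2\rho_c$. The admissible parameters are therefore the sufficiently regular tuples of even integers. If the gap is large, we obtain a nonzero function $f_v=O(\|x\|^{-N})$ with the infinitesimal character of $\sigma_v^\circ$. By Harish-Chandra's lemma, $f_v$ is fixed by convolution with some function in $C_c^\infty(G_m(F_v))$. Its derivatives thus satisfy the same bound.

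If $\sigma$ occurs in $K_f$, then $\sigma_v$ has this infinitesimal character. Being generic and unitary, $\sigma_v$ is induced from characters $\arg(z)^{l_i}(z\bar z)^{\nu_i}$ with $|\RE\nu_i|<\frac12$. The numbers $\nu_i+l_i/2$ are the integers $k_{v,i}$ in some order. This forces $\nu_i=0$ and $\sigma_v\simeq\sigma_v^\circ$.
\end{proof}

\subsection{The Whittaker transform}\label{ss:whittaker}

For an $N$-test function $f_v$, put
\[
f_v^\psi(g)=\int_{N_m^H(F_v)\backslash N_m(F_v)}f_v(ug)\psi_v(u)\rd u.
\]
Orbits of unipotent groups in an affine variety are closed. So for $N$ large in terms of $m$, this integral and those in the next proof converge absolutely, locally uniformly in $g$.

\begin{lemma}\label{le:injective}
If $f_v\neq0$, then $f_v^\psi\neq0$.
\end{lemma}

\begin{proof}
For $1\leq j\leq m$, let $N^{(j)}\subseteq N_m$ be the subgroup of matrices whose first $j$ columns are those of the identity. Define $f_j$ like $f_v^\psi$, with $N^{(j)}$ in place of $N_m$. Then $f_1=f_v^\psi$ and $f_m=f_v$. It suffices to show that $f_{j-1}=0$ implies $f_j=0$.

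The mirabolic subgroup of $H_j(F_v)$ normalizes $N^{(j)}$ and preserves its character. Hence it acts on $f_j$ on the left by a positive character. For fixed $g$, consider the continuous integrable function
\[
y\longmapsto f_j\left(\begin{pmatrix}1_{j-1}&y\\&1\end{pmatrix}g\right)
\]
on $(E_v/F_v)^{j-1}$. The characters of this group are $y\mapsto\psi_v(\xi y)$ with $\xi\in F_v^{j-1}$. For $\xi\neq0$, the Fourier transform at $\xi$ is a multiple of $f_{j-1}(hg)$, where $h\in H_{j-1}(F_v)$ has last row $\xi$. If $f_{j-1}=0$, the Fourier transform vanishes, and so $f_j(g)=0$.
\end{proof}

\section{Simple central zeros}\label{s:proof}

In this section, we express the periods through Rankin--Selberg integrals (Subsection~\ref{ss:fourier}), choose the datum (Subsection~\ref{ss:main_term}), and finish the proof (Subsection~\ref{ss:end}).

\subsection{Fourier expansion in corank two}\label{ss:fourier}

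For $m=n-2$, a row vector $x$ of length $m$ and a scalar $t$, define the following elements of $G_{n-1}$:
\[
\bar{\mathrm u}(x)=\begin{pmatrix}1_m&\\x&1\end{pmatrix},\qquad \tau(t)=\begin{pmatrix}1_m&\\&t\end{pmatrix}.
\]

\begin{definition}
If $m\geq n-1$, every factorizable datum is called \emph{admissible}, and we put $b(g)=1$ for $g\in G_m(F_S)$.

If $m=n-2$, a factorizable datum is \emph{admissible} if the restriction of $W$ to $G_{n-1}(F_S)$ is supported on the open set where the lower right entry is invertible, and is given there by
\begin{equation}\label{eq:admissible}
W(u\,g\,\tau(t)\bar{\mathrm u}(x))=\psi(u)\,\mathrm{w}(g)\alpha(t)\vartheta(x),\qquad u=\begin{pmatrix}1_m&*\\&1\end{pmatrix}.
\end{equation}
Here $\mathrm{w}\in C_c^\infty(N_m(F_S)\backslash G_m(F_S),\psi)$, while $\alpha\in C_c^\infty(E_S^\times)$ and $\vartheta\in C_c^\infty(E_S^m)$ are nonnegative with $\alpha(1)=\vartheta(0)=1$. In this case, we put
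\[
b(g)=|\det g|\int_{F_S^m}\vartheta(xg)\rd x.
\]
\end{definition}

By (K), every factorizable triple $(\mathrm{w},\alpha,\vartheta)$ comes from a datum. The function $b$ is positive and left $H_m(F_S)$-invariant. If the nonarchimedean part of $g$ lies in a compact set, then $b(g)^{-1}\ll\|g_\infty\|^{N_2}$, with $N_2$ depending only on $m$ and $[F:\mathbb{Q}]$.

\begin{lemma}\label{le:fourier}
Let $m<n$, let $\varphi$ be admissible, and let $g'\in H_n(\bA^S)$. There is a finite sum $\varphi[g']\in\Pi$ of factorizable vectors such that
\[
b(g)^{-1}|\det g|^s\,\cP(s,\Pi(gg')\varphi)=\int_{[H_m]}\varphi[g']^\flat(hg)|\det hg|^s\rd h
\]
for all $g\in G_m(F_S)$ and $|s|\leq\frac18$. If $m=n-1$, we may take $\varphi[g']=\Pi(g')\varphi$.
\end{lemma}

\begin{proof}
The case $m=n-1$ is the definition of $\cP$. Let $m=n-2$, and write the elements of $J$ as $\mathrm{u}(y)\bar{\mathrm u}(x)h$. For $\xi\in E^{n-1}$, the character $y\mapsto\psi(\xi y)$ is trivial on $\bA^{n-1}$ exactly when $\xi\in F^{n-1}$. Integrating over $y$, we get
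\[
\cP(s,\Pi(gg')\varphi)=\int_{[H_m]}|\det h|^s\int_{F^m\backslash\bA^m}\sum_{(\xi',t)\in F^m\times F}\varphi_{(\xi',t)}(\bar{\mathrm u}(x)hgg')\rd x\rd h.
\]
If $\gamma\in G_{n-1}(F)$ has last row $(\xi',t)$, the lower right entry of $\gamma\bar{\mathrm u}(x)hg$ is $t$. So the terms with $t=0$ vanish by the support condition on $W$.

Write $\varphi_*=\varphi_{(0,\dots,0,1)}$. For $t\neq0$, we have $\varphi_{(\xi',t)}(\cdot)=\varphi_*(\tau(t)\bar{\mathrm u}(t^{-1}\xi')\,\cdot)$. The sum over $\xi'$ thus unfolds the integral over $x$. Using $\bar{\mathrm u}(x)h=h\bar{\mathrm u}(xh)$, we obtain
\[
\cP(s,\Pi(gg')\varphi)=\int_{[H_m]}|\det h|^{s-1}\sum_{t\in F^\times}\int_{\bA^m}\varphi_*(h\tau(t)\bar{\mathrm u}(x)gg')\rd x\rd h.
\]
By \eqref{eq:admissible} and the Whittaker expansion of $\varphi_*$,
\[
\varphi_*(h\tau(t)\bar{\mathrm u}(x)gg')=\vartheta(x_Sg)\,\varphi_*(hg\,\tau(t)\bar{\mathrm u}(x^S)g').
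\]
The integral of $\vartheta(x_Sg)$ over $x_S$ is $|\det g|^{-1}b(g)$.

The last factor vanishes unless $t$ lies in the support of $\alpha$ at $S$. Moreover, $\Pi(g')\varphi$ is fixed by $\mathrm{u}(y)$ for $y$ in an open compact subgroup outside $S$. So that factor also vanishes unless $(tx^S,t)$ lies in a compact set outside $S$, which depends only on $g'$. Thus $t$ runs over a finite set and $x^S$ over a compact open set, both independent of $h$ and $g$. The lemma holds with
\[
\varphi[g']=\sum_t\int\Pi(\tau(t)\bar{\mathrm u}(x^S)g')\varphi\rd x^S,
\]
the sum and the integral being taken over these sets.
\end{proof}

\subsection{Nonvanishing of the main term}\label{ss:main_term}

For admissible data, both $b$ and $\cB$ are products over $v\in S$.

\begin{lemma}\label{le:nonzero}
Let $N$ be sufficiently large in terms of $\Pi$ and $m$. For $v\in S$ and every nonzero $N$-test function $f_v$, there is an admissible local datum $D_v$ such that
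\begin{equation}\label{eq:local}
\int_{X_v}f_v(g)\,b_v(g)^{-1}\cB_v(g\cdot D_v)\rd g\neq0.
\end{equation}
\end{lemma}

\begin{proof}
We drop $v$ and $F_v$ from the notation. If $m=n-1$, use (K) to choose $W$ with an arbitrary restriction $\mathrm{w}\in C_c^\infty(N_m\backslash G_m,\psi)$. The integral in \eqref{eq:local} is then
\[
\int_{N_m^H\backslash G_m}f(g)\mathrm{w}(g)\rd g=\int_{N_m\backslash G_m}f^\psi(g)\mathrm{w}(g)\rd g.
\]
By Lemma~\ref{le:injective}, this is nonzero for some $\mathrm{w}$.

If $m=n-2$, we compute $\beta$ on the open cell of elements $h\tau(t)\bar{\mathrm u}(x)$, where the invariant measure is $|\det h|^{-1}|t|^m\rd h\rd^\times t\rd x$. This gives
\[
b(g)^{-1}\cB(g\cdot D)=\int_{F^\times}\alpha(t)|t|^m\rd^\times t\cdot\int_{N_m^H\backslash H_m}\mathrm{w}(hg)|\det hg|^{-1}\rd h.
\]
The first factor is positive, and we conclude as before.

Let $m=n$, and let $P\subseteq G_n$ be the stabilizer of $e_n$. The integral of the absolute value defining $\cB(g\cdot D)$ grows at most polynomially in $g$, with an exponent independent of $D$, by the argument of Corollary~\ref{co:uniform}. So for large $N$, the integral in \eqref{eq:local} converges absolutely and equals
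\[
\int_{N_n^H\backslash G_n}f(g)W(g)\Phi(e_ng)|\det g|\rd g=\int_{P\backslash G_n}\Phi(e_ng)|\det g|\,I_W(g)\rd g,
\]
where
\begin{align*}
I_W(g)&=\int_{N_{n-1}\backslash G_{n-1}}f^\psi(pg)W(pg)|\det p|^{-1}\rd p\\
&=\int_{H_{n-1}\backslash G_{n-1}}\int_{F^{n-1}}f(\mathrm{u}(\delta y)pg)\,\beta\bigl(\Pi(\mathrm{u}(\delta y)pg)W\bigr)|\det p|^{-1}\rd y\rd p.
\end{align*}
The image of $\mathrm{u}(\delta y)p$ in $X$ has upper blocks $(p^\tc)^{-1}p$ and $2\delta(p^\tc)^{-1}y$. For suitable representatives $p$, both $p$ and $y$ are therefore bounded by a power of the height of this image. As $\beta$ is continuous, the second expression and dominated convergence show that $I_W$ is continuous for large $N$.

Choose $g$ with $f^\psi(g)\neq0$. By (K) applied to $\Pi(g)W$, the first expression is nonzero for some $W$. It remains to take $\Phi\geq0$ concentrated near $e_ng$.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:end}

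\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $S$ to contain a nonarchimedean split place $v_1$ and a nonsplit place $v_2$, as follows. If $n$ is even, $v_2$ is a place satisfying \eqref{eq:hyp}. If $n$ is odd, $v_2$ is an inert place at which $\Pi$ and $\psi$ are unramified. Fix a supercuspidal inertial class $\mathfrak{s}$ at $w_1$.

We will choose the characters $\chi_{v,i}$ so that
\begin{equation}\label{eq:sign}
\prod_{v\in S\text{ nonsplit}}\ \prod_{i=1}^m\epsilon_v(\chi_{v,i})=-1.
\end{equation}
If $n$ is even, let $\chi_{v_2,1}$ be the character in \eqref{eq:hyp}, and take all the others with $\epsilon_v(\chi_{v,i})=1$, using Lemma~\ref{le:root}(3). If $n$ is odd, take all the integers $k_{v,i}$ large and positive. This fixes the archimedean signs by Lemma~\ref{le:root}(5), and we adjust the product at $v_2$ by Lemma~\ref{le:root}(4). In both cases, once the nonarchimedean characters are fixed, \eqref{eq:sign} can still be achieved with arbitrarily large gaps.

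We make the choices in the following order.
\begin{enumerate}
\item At the nonarchimedean $v\in S$, fix the characters, then $f_v$ by Proposition~\ref{pr:test}, then $D_v$ by Lemma~\ref{le:nonzero}.
\item Let $N_1$ be given by Corollary~\ref{co:uniform}, for a compact set of representatives of the supports of these $f_v$. Take $N$ large enough for Section~\ref{s:test} and Lemma~\ref{le:nonzero}, and such that $\|x\|^{N_1+N_2-N}$ is integrable on $X_v$ for archimedean $v$.
\item At the archimedean places, fix characters with sufficiently large gaps, then $f_v$, then $D_v$.
\end{enumerate}

Let $\cF$ be the set of cuspidal representations $\sigma$ that satisfy (1)--(3) of Proposition~\ref{pr:test} and, if $m\geq n-1$, are unramified outside $S\cup\{v_0\}$. Recall that $n$ is even if $m=n-2$. By \eqref{eq:sign} and Lemma~\ref{le:root}(1,2), the function $L(s,\Pi\times\sigma)$ vanishes to odd order at $\frac12$ for every $\sigma\in\cF$. Suppose that none of these zeros is simple.

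Put $X_S=\prod_{v\in S}X_v$ and $f_S=\bigotimes_{v\in S}f_v$, and consider the first moment
\[
M_k(s)=\int_{X_S}f_S(g)\,b(g)^{-1}|\det g|^s\cQ_k(s,g\cdot D)\rd g.
\]
By Corollary~\ref{co:uniform}(2), it is holomorphic for $|s|<\frac18$ and may be differentiated under the integral sign. By the same corollary, dominated convergence, and Lemma~\ref{le:nonzero},
\begin{equation}\label{eq:limit}
\lim_{k\to\infty}\Delta_k(M_k)=c\cdot L^S(1,\Pi,\As^+)\int_{X_S}f_S(g)\,b(g)^{-1}\cB(g\cdot D)\rd g\neq0.
\end{equation}
We will reach a contradiction by showing that $M_k(0)=M_k'(0)=0$ for every $k$.

Suppose that $m<n$. The bound for $\cQ_k^{\mathrm{abs}}$ allows us to exchange the integral over $X_S$ with the integral over $g'$ in \eqref{eq:Q}, uniformly in $s$. By Lemma~\ref{le:fourier}, it suffices to show, for each $g'$ with $\Phi_k^S(og')\neq0$, that the function
\[
M(s,g')=\int_{X_S}f_S(g)\int_{[H_m]}\varphi[g']^\flat(hg)|\det hg|^s\rd h\rd g
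\]
vanishes to order at least two at $0$.

Let $K'=\prod_{v\notin S}K'_v$ be an open compact subgroup of $G_m(\bA^S)$ fixing $\varphi[g']$. If $m=n-1$, the integral solutions of $xy=1$ form one orbit under $H_n(O_{F_v})$. In that case, for $v\neq v_0$, we may thus take $g'_v\in H_n(O_{F_v})$ and $K'_v=G_m(O_{F_v})$. Let $f$ be the product of $f_S$ and the characteristic function of $H_m(\bA^S)K'$. Up to a positive constant,
\[
M(s,g')=\int_{[G_m]}\varphi[g']^\flat(g)\,K_f(g)|\det g|^s\rd g.
\]
By Proposition~\ref{pr:test}, $K_f$ lies in the closure of $\bigoplus_{\sigma\in\cF}\sigma$ in $L^2(\bA^\times\backslash[G_m])$. Since $\varphi[g']^\flat$ is rapidly decreasing, the value and the derivative at $s=0$ of this integral depend continuously on $K_f$ in $L^2$. By (RS) and our supposition, both vanish when $K_f$ is replaced by a factorizable vector in any $\sigma\in\cF$. Hence they vanish for $K_f$.

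Suppose that $m=n$. Choose $K'$ fixing $\varphi$ and $\Phi_k$, with $K'_v=G_n(O_{F_v})$ for $v\neq v_0$, and define $f$ as above. Up to a positive constant,
\[
M_k(s)=\int_{\bA^\times\backslash[G_n]}\varphi(g)\mathscr{E}(g,\Phi_k,s)K_f(g)\rd g.
\]
Near $s=0$, the product $\varphi\cdot\mathscr{E}(\cdot,\Phi_k,s)$ is a holomorphic function with values in $L^2$. The same argument gives $M_k(0)=M_k'(0)=0$.

This contradicts \eqref{eq:limit}. So $L(s,\Pi\times\sigma)$ has a simple zero at $\frac12$ for some $\sigma\in\cF$. This $\sigma$ has the required archimedean components, and $\sigma_{w_1}\in\mathfrak{s}$. As there are infinitely many classes $\mathfrak{s}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:cm}]
At an archimedean place, $\Pi_1$ is induced from characters $\arg^{l_j}$ with distinct $l_j\equiv n-1\bmod2$, by Clozel's purity lemma \cite{Clo}. Moreover, $\Pi_1$ is conjugate symplectic for even $n$ and conjugate orthogonal for odd $n$ \cite[Section~2.5]{Mok}.

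If $n$ is odd, apply Theorem~\ref{th:main} to $\Pi=\Pi_1\otimes\mu$, and put $\Pi_2=\sigma$. If $n$ is even, then \eqref{eq:hyp} holds for $\Pi=\Pi_1$ by Lemma~\ref{le:root}(5), and we put $\Pi_2=\sigma\otimes\mu^{-1}$. In both cases, the archimedean exponents of $\Pi_2$ are distinct and congruent to $m-1$ modulo $2$. Thus $\Pi_2$ is regular algebraic.
\end{proof}

\begin{remark}\label{re:odd}
Proposition~\ref{pr:asymptotic} and Lemma~\ref{le:fourier} hold for odd $n$ and $m=n-2$ as well. However, the sum over $t$ allows $\sigma$ to ramify at inert places outside $S$. For even $n$ this does not affect the root number, by Lemma~\ref{le:root}(2). For odd $n$ it does, so the derivative of the moment may also involve central values with root number $+1$. We have not separated these from the central derivatives.
\end{remark}

\end{document}
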